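# Stable Kasner singularities below the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in spacetime dimensions 8, 9 and 10 there are spatially compact vacuum Kasner spacetimes whose curvature singularity survives every small perturbation of the initial data. No symmetry is assumed. Each perturbed development contains observers for whom the geometry converges to a Kasner geometry, without oscillation. In dimension 7, and for the four-dimensional Einstein–Maxwell–dilaton equations with the string coupling, the same holds for open sets of data accumulating at a Kasner solution. In all these cases no Kasner solution is subcritical, and generic singularities are predicted to oscillate.

The proof builds on Petersen's observation that a single observer sees only finitely many unstable modes. We find vacuum exponents with only six such modes, and remove them by moving the observer.

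## 1. Introduction

Fournodavlos, Rodnianski and Speck [FRS] proved that the Big Bang of a Kasner solution is nonlinearly stable if its exponents are *subcritical*:
$$p_I+p_J-p_L<1\qquad\text{for all } I\ne J \text{ and all } L. \tag{1.1}$$
In vacuum, such exponents exist only in spacetime dimension $n+1\ge 11$ [DHS]. Below this critical dimension, the heuristics of Belinskii, Khalatnikov and Lifshitz (BKL) and their extensions [BKL, DHS, DHN] predict that a generic solution oscillates forever.

These heuristics describe a typical point of space. They leave open whether *every* observer must oscillate, and they do not prove that the curvature of a perturbed Kasner spacetime blows up anywhere. We obtain the following answers.

- In dimensions 8, 9 and 10, curvature blow-up with Kasner asymptotics along some observers persists under **all** small perturbations of suitable vacuum Kasner spacetimes (Theorem 1.3).
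- In dimensions 7 to 10, there are open sets of vacuum data on the torus with non-oscillating observers. So it is false that every observer oscillates for generic data (Theorem 1.4).
- The latter conclusion also holds in dimension 4, for a matter model that is predicted to oscillate (Theorem 1.4).

The key idea is taken from Petersen [P]. In the causal future of one observer, a Kasner spacetime has a scaling symmetry. Differentiation in $x_j$ shifts the growth rate of a self-similar mode by $1-p_j$, while a crude energy estimate caps all growth rates. The modes are therefore polynomials in $x$, and only finitely many of them grow.

Petersen uses this to describe the linear instability in dimension 4. We use it to prove nonlinear stability. The observers form an $n$-parameter family, so if at most $n$ modes grow, one can hope to cancel all of them by choosing the observer. This turns out to be possible in vacuum as soon as $n\ge6$.

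### 1.1. Kasner solutions and Kasner observers

The *field equations* are either the vacuum equations in dimension $n+1$ or, for $n=3$, the Einstein–Maxwell–dilaton equations with coupling $a>0$:
$$\mathrm{Ric}_{\mu\nu}=2\partial_\mu\phi\,\partial_\nu\phi+2e^{-2a\phi}\big(F_{\mu\kappa}F_\nu{}^\kappa-\tfrac14F^2g_{\mu\nu}\big),$$
$$\Box\phi=-\tfrac a2e^{-2a\phi}F^2,\qquad dF=0,\qquad d(e^{-2a\phi}*F)=0 .$$
The coupling $a=1$ arises in string theory. A *Kasner solution* is
$$g=-dt^2+\sum_{j=1}^nt^{2p_j}dx_j^2,\quad \phi=b\log t,\quad F=0,\qquad \sum p_j=\sum p_j^2+2b^2=1,$$
with $b=0$ in vacuum. We put $q_j=1-p_j$ and assume that all $q_j>0$. This excludes only the flat case.

**Definition 1.1.** The *rates* of a Kasner solution are the numbers $q_L-q_I-q_J$, indexed by $I<J$ and $L$. With matter, we add the six numbers $-p_I\pm ab$. The solution is *admissible of index $m$* if no rate is zero, exactly $m$ rates are positive, and every rate is smaller than $\min_jq_j$.

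In vacuum, (1.1) says that all rates are negative. The last condition in Definition 1.1 says that multiplying a growing mode by any $x_j$ makes it decay inside the observer's horizon.

**Definition 1.2.** A past inextendible timelike curve $\gamma$ in a globally hyperbolic spacetime is a *Kasner observer* if the following holds for some Cauchy hypersurface $\Sigma'$. On a neighbourhood of $J^+(\gamma)\cap I^-(\Sigma')$ there are a time function $t>0$ and an orthonormal frame such that:

- $t$ restricts to proper time on $\gamma$, and tends to $0$ at its past end;
- the curvature components satisfy, uniformly and for some $c>0$,
$$t^2R_{\alpha\beta\mu\nu}=\mathring R_{\alpha\beta\mu\nu}+O(t^c),$$
where $\mathring R$ is the curvature at $t=1$ of a Kasner solution, in an orthonormal frame.

Two Kasner observers are *separated* if their causal futures are disjoint for small $t$.

In the causal future of a Kasner observer, $t^4$ times the Kretschmann scalar has a positive limit. All other scale-normalized polynomial invariants of the curvature converge as well. In particular there are no BKL oscillations.

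### 1.2. Main results

All initial data are smooth and satisfy the constraints. Sets of data carry the $C^\infty$ topology, and *development* means maximal globally hyperbolic development. We write $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$.

For $n\ge6$, let $\mathcal P_n$ be the set of vacuum exponents, labelled so that $q_1\le\dots\le q_n$, which satisfy
$$q_3+q_4<q_n<\min(q_1+q_5,\ 2q_1+q_2),\qquad q_{n-1}<q_1+q_2. \tag{1.2}$$
This relatively open set is non-empty, and its elements are admissible of index 6 (Lemma 4.1). For $n=6$, an example is $p\approx(0.411,0.411,0.411,0.411,-0.077,-0.565)$.

#### 1.2.1. Stability under all perturbations

**Theorem 1.3 (Stable curvature blow-up).** *Let $n\ge7$. There is a closed manifold $\Sigma$, a finite quotient of $\mathbb T^n$ to which all Kasner metrics descend, with the following property. For each $p\in\mathcal P_n$, the Kasner data at $t=1$ have a neighbourhood $\mathcal U$, in the set of all vacuum data on $\Sigma$, such that the development of every element of $\mathcal U$ contains a Kasner observer. In particular, its Kretschmann scalar is unbounded.*

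*More precisely, there are mutually separated Kasner observers through all points of a compact subset of a Cauchy hypersurface, of topological dimension at least $n-6$.*

The manifold is explicit, and it can be chosen orientable if $n\ge8$.

#### 1.2.2. Stable spikes on the torus

**Theorem 1.4 (Stable spikes).** *Consider one of the following Kasner solutions on $(0,\infty)\times\mathbb T^n$.*

1. *Vacuum, with $n\ge6$ and $p\in\mathcal P_n$. Put $m=6$.*
2. *Einstein–Maxwell–dilaton, with $n=3$, $1/\sqrt3<a<\sqrt3$, $p_j=1/3$ and $b=1/\sqrt3$. Put $m=3$.*

*There is an open set of data, whose closure contains the Kasner data at $t=1$, such that every corresponding development contains a family of mutually separated Kasner observers. This family meets a Cauchy hypersurface in a Lipschitz disc of dimension $n-m$.*

**Remark 1.5.** For $a\ge1/\sqrt3$, no Kasner solution of the matter model has only negative rates; compare [DHRW]. Indeed, suppose that all $p_j>c:=|ab|$. Then $c<1/3$ and $\sum p_j^2<1-4c+6c^2$, while $2b^2\le6c^2$. This contradicts the Kasner relations.

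**Remark 1.6.** We do not determine the fate of the remaining observers. The prediction that *almost every* observer oscillates is neither proved nor contradicted. We also make no claim in vacuum for $n\le5$, where Lemma 4.1 shows that our criterion cannot be met.

#### 1.2.3. Relation to previous literature

Stable vacuum Big Bang formation without symmetry was proved for $n\ge38$ by Rodnianski and Speck [RS], and for $n\ge10$ in [FRS]. The large-data and localized results [OPR, FGR, BO, FG] remain in the subcritical regime. Outside that regime, Fournodavlos and Luk [FL] construct Kasner-like vacuum singularities without symmetry. They require a structure coefficient to vanish identically, which costs one free function. To our knowledge, no open set of vacuum data in dimensions 7 to 10 was previously known to produce a Kasner-like singular point.

The closest analogues of our observers are the spikes in Gowdy spacetimes, constructed by Rendall and Weaver [RW] and analysed by Ringström [R1] and Li [L]. There a single growing mode has an isolated zero, within a symmetry class whose generic behaviour is already non-oscillatory.

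Besides the idea from [P], we use several known tools. The combination of low-order ODE estimates with a crude high-order energy estimate comes from [RS, FRS]. The hyperbolicity of harmonic slicing goes back to [CR], and our frame system is close to that of [FS]. The shooting argument is Ważewski's [W]. Merle and Zaag [MZ] trade unstable modes against the position of a singularity. Their modes are generated by symmetries, whereas ours are true instabilities.

### 1.3. Outline of the proof

**Step 1** (Sections 2 and 3) reduces the problem to finite dimensions. We use a harmonic time $\tau$ and work in a cone of radius $e^{-\lambda\tau}$ about one observer. The number $\lambda$ is smaller than every $q_j$, so the cone contains the horizon. It is also larger than every rate. Each spatial derivative lowers the growth rate by $\lambda$, so only the values at the centre can grow. Either the observer is a Kasner observer, or these values leave a shrinking ball in a definite direction $\Psi\in\mathbb R^m\setminus\{0\}$.

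**Step 2** (Section 4) chooses the observer. If there were no Kasner observer, $\Psi$ would be a nowhere vanishing section of a vector bundle of rank $m$ over space. For Theorem 1.3 we choose $\Sigma$ so that the top Stiefel–Whitney class of this bundle is non-zero. For Theorem 1.4 we construct data for which Brouwer's theorem gives the contradiction.

Throughout, we use the standard local existence, uniqueness and Cauchy stability theory for the field equations [CB, R2].

## 2. The equations in harmonic time

Write $g=-N^2d\tau^2+h$, where $\Box\tau=0$ and $\tau$ increases to the past. Let $e_0=N^{-1}\partial_\tau$. Let $e_1,\dots,e_n$ be an orthonormal frame tangent to the slices and Fermi–Walker transported along $e_0$. Near a spacelike hypersurface, this gauge is determined by a choice of coordinates, of $N>0$, and of the frame on that hypersurface.

Put $k_{IJ}=-g(\nabla_{e_I}e_0,e_J)$. Summing over repeated frame indices, define
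$$E_I=Ne_I,\qquad K=Nk,\qquad Q=(\operatorname{tr}K)\,\mathrm{id}-K,\qquad A_I=E_I\log N,$$
$$\Gamma_{IJL}=Ng(\nabla_{e_I}e_J,e_L),\qquad [E_I,E_J]=C_{IJL}E_L .$$
Then $C_{IJL}=\Gamma_{IJL}-\Gamma_{JIL}+A_I\delta_{JL}-A_J\delta_{IL}$. By Koszul's formula, $(\Gamma,A)\mapsto(C,A)$ is a linear isomorphism. With matter we also use
$$\Pi=\partial_\tau\phi,\quad \Phi_I=E_I\phi,\quad \mathcal E_I=Ne^{-a\phi}F(e_I,e_0),\quad \mathcal B_I=\tfrac12Ne^{-a\phi}\epsilon_{IJL}F(e_J,e_L).$$
We group the variables as
$$X=(K,\Pi),\qquad S=(C,A,\Phi,\mathcal E,\mathcal B),\qquad U=(X,S),$$
omitting the matter variables in vacuum. A Kasner solution, with $\tau=-\log t$ and $N=t$, has $E_I=t^{q_I}\partial_I$ and constant
$$\mathring U=(\mathring X,0),\qquad \mathring X=(\operatorname{diag}p,-b).$$

Below, $\operatorname{lin}(EU)$ denotes a constant-coefficient linear combination of the derivatives $E_IU$. The symbol $*$ denotes a constant bilinear map.

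**Lemma 2.1.** *Every solution of the field equations satisfies*
$$\partial_\tau\log N=-\operatorname{tr}K,\qquad \partial_\tau E_I=-Q_{IJ}E_J, \tag{2.1}$$
$$\partial_\tau X=\operatorname{lin}(EU)+S*S,\qquad \partial_\tau S=\Lambda(X)S+\operatorname{lin}(EU)+S*S, \tag{2.2}$$
$$\partial_\tau U=B^IE_IU+U*U, \tag{2.3}$$
$$(\operatorname{tr}K)^2-|K|^2-2\Pi^2=\operatorname{lin}(EU)+S*S. \tag{2.4}$$
*Here $\Lambda$ is linear in $X$. The matrix $\Lambda(\mathring X)$ is diagonal, and its entries are the rates and copies of the $-q_I$. The $B^I$ are constant matrices, symmetric for a fixed inner product $\langle\cdot,\cdot\rangle_*$.*

*Proof.* The equation $\Box\tau=0$ says that $\sqrt{\det h}/N$ is independent of $\tau$. Fermi–Walker transport gives $[\partial_\tau,e_I]=K_{IJ}e_J$. This proves (2.1). Differentiating the definitions of $C$ and $A$ gives
$$\begin{aligned}\partial_\tau C_{IJL}&=C_{IJM}Q_{ML}-Q_{IM}C_{MJL}-Q_{JM}C_{IML}-E_IQ_{JL}+E_JQ_{IL},\\ \partial_\tau A_I&=-Q_{IJ}A_J-E_I\operatorname{tr}K.\end{aligned} \tag{2.5}$$
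The second fundamental form obeys
$$e_0k_{IJ}-(\operatorname{tr}k)k_{IJ}=\big(\mathrm{Ric}_h-N^{-1}\mathrm{Hess}_hN-\mathrm{Ric}_g\big)_{IJ}.$$
By (2.1), the left-hand side equals $N^{-2}\partial_\tau K_{IJ}$. Hence
$$\partial_\tau K_{IJ}=E_L\Gamma_{(IJ)L}-E_{(I}W_{J)}+S*S,\qquad W_J:=A_J+\Gamma_{LJL}. \tag{2.6}$$
The matter equations are
$$\begin{aligned}\partial_\tau\Pi&=E_I\Phi_I+S*S,\\ \partial_\tau\Phi_I&=-Q_{IJ}\Phi_J+E_I\Pi,\\ \partial_\tau\mathcal E_I&=-K_{IJ}\mathcal E_J+a\Pi\mathcal E_I+\epsilon_{IJL}E_J\mathcal B_L+S*S,\\ \partial_\tau\mathcal B_I&=-K_{IJ}\mathcal B_J-a\Pi\mathcal B_I-\epsilon_{IJL}E_J\mathcal E_L+S*S.\end{aligned} \tag{2.7}$$
Equations (2.5)–(2.7) give (2.2) and the form of $\Lambda(\mathring X)$. Equation (2.4) is the Hamiltonian constraint.

The momentum constraint reads $E_IK_{IJ}-E_J\operatorname{tr}K=U*U$. With its help, (2.5) becomes
$$\partial_\tau\Gamma_{IJL}=E_LK_{IJ}-E_JK_{IL}+U*U,\qquad \partial_\tau W_J=-E_IK_{IJ}+U*U.$$
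Together with (2.6) and (2.7), this is (2.3). Take
$$|U|_*^2=|K|^2+\tfrac12|\Gamma|^2+|W|^2+\Pi^2+|\Phi|^2+|\mathcal E|^2+|\mathcal B|^2.$$
Since $\Gamma_{IJL}=-\Gamma_{ILJ}$, the gravitational part of $\langle U',B^LU\rangle_*$ is
$$K'_{IJ}\Gamma_{IJL}+\Gamma'_{IJL}K_{IJ}-K'_{LJ}W_J-W'_JK_{LJ},$$
which is symmetric in $U$ and $U'$. The matter part is symmetric by (2.7). ∎

## 3. The dynamics seen by one observer

Fix an admissible Kasner solution of index $m\ge1$. Split $S=(S^+,S^-)$, where $S^+\in\mathbb R^m$ consists of the components with positive rate. Let $\nu$ be the largest rate. Choose $\lambda$ and $\sigma>0$ such that
$$\nu+4\sigma\le\lambda\le\min_jq_j-4\sigma$$
and every rate has absolute value at least $4\sigma$.

### 3.1. Similarity coordinates

For $x_0\in\mathbb R^n$, consider the cone
$$\Omega(x_0)=\{\tau\ge0,\ |x-x_0|\le e^{-\lambda\tau}\}.$$
The coordinate $\xi=e^{\lambda\tau}(x-x_0)$ ranges over the closed unit ball $\mathbb B$. Put $D_j=\partial_{\xi_j}$ and $E_I=Y_I^jD_j$, so that $Y_I^j=e^{\lambda\tau}E_I^j$. The time derivative at fixed $x$ becomes $\mathcal T=\partial_\tau+\lambda\,\xi\cdot D$, and
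$$D^\alpha\mathcal T=(\mathcal T+\lambda|\alpha|)D^\alpha. \tag{3.1}$$
This is our version of the commutation relation behind the annihilation operators of [P].

Let $V=(U-\mathring U,Y)$. By Lemma 2.1, it solves both
$$\mathcal TV=MV+\mathsf A^j(V)D_j V+V*V \tag{3.2}$$
and
$$\mathcal TV=M'V+\mathsf B^j(V)D_jV+V*V, \tag{3.3}$$
with constant matrices $M,M'$, and with $\mathsf A^j,\mathsf B^j$ linear in $V$. Each form has its own advantage:

- $M$ is diagonal. It equals $0$ on $X$, $\Lambda(\mathring X)$ on $S$, and $\lambda-q_I$ on $Y_I$. Thus $M\le\nu$.
- The $\mathsf B^j$ are symmetric for $\langle\cdot,\cdot\rangle_*$, extended by the Euclidean product on $Y$.

Choose an integer $l\ge2$ with $\lambda(l-n/2)\ge\|M'\|_*+4\sigma$, and put $r=l+n+1$. For $j\ge r-1$, define
$$[V]_j^2=\sum_{1\le|\alpha|<l}|D^\alpha V(0)|^2+\sum_{l\le|\alpha|\le j}\int_{\mathbb B}|D^\alpha V|_*^2\,d\xi,\qquad \|V\|_j^2=|V(0)|^2+[V]_j^2.$$
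Here $|\cdot|$ is the Euclidean norm of the independent components. By Sobolev embedding and Poincaré's inequality, $\|\cdot\|_j$ is equivalent to the $H^j(\mathbb B)$ norm. Note that $[V]_j=\|V-V(0)\|_j$.

### 3.2. The basic estimates

In what follows, $V$ always comes from a smooth solution of the field equations on a truncated cone, and a prime denotes $d/d\tau$. Define
$$u(\tau)=S^+(\tau,0),\qquad w(\tau)^2=|S^-(\tau,0)|^2+[V(\tau)]_r^2.$$

**Proposition 3.1.** *There are $\varepsilon_0,C_0>0$ such that the following holds for $\varepsilon\le\varepsilon_0$. While $\|V\|_r\le\varepsilon$,*
$$\begin{aligned}\tfrac12(|u|^2)'&\ge4\sigma|u|^2-C_0\varepsilon(|u|^2+w^2),\\ \tfrac12(w^2)'&\le-3\sigma w^2+C_0\varepsilon(|u|^2+w^2),\end{aligned} \tag{3.4}$$
*and at $\xi=0$,*
$$|X'|\le C_0\varepsilon(|u|+w),\qquad \tfrac12(|Y|^2)'\le-3\sigma|Y|^2. \tag{3.5}$$
*Let $\tilde V$ be a second solution with $\|\tilde V\|_r\le\varepsilon$. Put $\hat V=V-\tilde V$, $\zeta=u-\tilde u$ and $\omega^2=\|\hat V\|_{r-1}^2-|\zeta|^2$. Then*
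$$\tfrac12(|\zeta|^2)'\ge4\sigma|\zeta|^2-C_0\varepsilon\|\hat V\|_{r-1}^2,\qquad \tfrac12(\omega^2)'\le C_0\varepsilon\|\hat V\|_{r-1}^2, \tag{3.6}$$
$$(\|\hat V\|_{r-1}^2)'\le C_0\|\hat V\|_{r-1}^2. \tag{3.7}$$

*Proof.* **Taylor coefficients.** Let $1\le|\alpha|<l$. Apply $D^\alpha$ to (3.2) and evaluate at $\xi=0$. Every nonlinear term is a product of two derivatives of $V$ of order at most $l$, and at least one has positive order. By (3.1),
$$(D^\alpha V(0))'=(M-\lambda|\alpha|)D^\alpha V(0)+O(\varepsilon[V]_r).$$
Moreover, $M-\lambda|\alpha|\le-4\sigma$.

**High derivatives.** Let $l\le|\alpha|\le r$ and $v=D^\alpha V$. By (3.3),
$$\partial_\tau v+(\lambda\xi_j-\mathsf B^j(V))D_jv=(M'-\lambda|\alpha|)v+\mathcal R_\alpha .$$
The remainder is a sum of products $D^\beta V*D^{\beta'}V$ with $|\beta|\le|\beta'|\le r$ and $1\le|\beta|+|\beta'|\le r+1$. Since $r\ge n+3$, the first factor is $O(\varepsilon)$ in $L^\infty$. Hence $\|\mathcal R_\alpha\|_{L^2}\le C\varepsilon[V]_r$.

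Pair the equation with $v$ and integrate by parts. The boundary term is
$$-\tfrac12\int_{\partial\mathbb B}\langle v,(\lambda-\xi_j\mathsf B^j(V))v\rangle_*,$$
which is non-positive for small $\varepsilon$. Therefore
$$\tfrac12(\|v\|_{L^2}^2)'\le\Big(\tfrac{n\lambda}2+\|M'\|_*-\lambda|\alpha|\Big)\|v\|_{L^2}^2+C\varepsilon[V]_r^2.$$
The bracket is at most $-4\sigma$, by the choice of $l$. Summing over all $\alpha$ and decreasing $\varepsilon_0$ gives
$$\tfrac12([V]_r^2)'\le-3\sigma[V]_r^2.$$

**Central values.** At $\xi=0$ we have $|EU|\le C\varepsilon w$. So (2.2) gives
$$X'=O(\varepsilon(|u|+w)),\qquad S'=\Lambda(\mathring X)S+O(\varepsilon(|u|+w)).$$
Also $Y'=(\lambda-Q)Y$ by (2.1). This proves (3.4) and (3.5).

**Differences.** From (3.3),
$$\mathcal T\hat V=M'\hat V+\mathsf B^j(V)D_j\hat V+\mathsf B^j(\hat V)D_j\tilde V+V*\hat V+\hat V*\tilde V,$$
and (3.2) gives the analogous equation. Repeat the first two steps up to order $r-1$. Each remainder term now has one derivative of $\hat V$ of order at most $r-1$, and one derivative of $V$ or $\tilde V$, with total order at most $r$. One of the two factors is controlled in $L^\infty$, because $r-1-r/2>n/2$. We obtain
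$$([\hat V]_{r-1}^2)'\le C\varepsilon\|\hat V\|_{r-1}^2.$$
Finally, $\hat V(0)'=M\hat V(0)+O(\varepsilon\|\hat V\|_{r-1})$. Since $M\ge4\sigma$ on $S^+$ and $M\le0$ on all other components, (3.6) and (3.7) follow. ∎

We decrease $\varepsilon_0$ so that $\|V\|_r\le\varepsilon_0$ implies $|Y|\le\lambda/4$ and $Q\ge\lambda$ on $\mathbb B$. A causal curve parametrized by $\tau$ has spatial velocity $v_IE_I$ with $|v|\le1$. Thus, along causal curves,
$$\frac{d}{d\tau}|\xi|\ge\lambda|\xi|-|Y|>0\qquad\text{where } |\xi|\ge\tfrac12. \tag{3.8}$$

**Lemma 3.2 (Continuation).** *Let $\varepsilon\le\varepsilon_0$. Suppose that initial data, a lapse and a frame are given on $x_0+\mathbb B$, with $\|V\|_r<\varepsilon$. Then there is a unique smooth solution in our gauge on $\Omega(x_0)\cap\{\tau<T\}$, with $\|V\|_r<\varepsilon$, where either $T=\infty$ or $\|V(\tau)\|_r\to\varepsilon$ as $\tau\to T$. Its interior embeds isometrically in the development of any data set that extends the given data.*

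*Proof.* Suppose smooth data with $\|V\|_r<\varepsilon$ are given on one closed cross-section of the cone. Extend them smoothly past its boundary, ignoring the constraints, and solve the reduced equations in wave gauge. The field equations then hold in the domain of dependence of the cross-section.

Solving $\Box\tau=0$ and transporting the coordinates and the frame produces our gauge near this compact cross-section. By (3.8), a short piece of the cone lies in its domain of dependence. This proves local existence. Uniqueness follows from (3.7), (2.1) and $\partial_\tau\phi=\Pi$.

Now suppose that $\|V\|_r<\varepsilon$ on $[0,T)$, with $T<\infty$. In the energy estimate of order $j>r$, the lower-order factor in each product is bounded in $L^\infty$ by the $H^{j-1}$ norm. Induction and Grönwall's inequality therefore bound all Sobolev norms. Hence $V$ extends smoothly to $\tau=T$. So do $\log N$, $\phi$ and the inverse of $(E_I^j)$, by their transport equations.

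If $\|V(T)\|_r<\varepsilon$, we restart at $T$. The two pieces join smoothly because they solve the same evolution equations.

By (3.8), every future inextendible causal curve in the interior of the cone reaches the open initial ball. The interior is thus a past globally hyperbolic development of that ball, and geometric uniqueness gives the embedding. ∎

### 3.3. The exit map

Suppose that data, a lapse and a frame are given on a convex open set $\mathcal O\subset\mathbb R^n$. Write $V_0=(U-\mathring U,(E_I^j))$, as a function of $x$. Let $\mathcal D$ be the set of $x_0$ with $x_0+\mathbb B\subset\mathcal O$. On the cone $\Omega(x_0)$, the initial value is $V(0,\xi)=V_0(x_0+\xi)$.

**Theorem 3.3 (The exit map).** *For each $\kappa\ge1$ there is a $\delta>0$ with the following property. Suppose that, for some $0<\eta\le\delta$,*
$$\sum_{|\alpha|\le r}\sup_{\mathcal O}|\partial^\alpha V_0|<\delta,\qquad \sup_{\mathcal O}|S|+\sum_{1\le|\alpha|\le r}\sup_{\mathcal O}|\partial^\alpha V_0|<\kappa\eta. \tag{3.9}$$
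*Then there are a relatively closed set $Z\subset\mathcal D$ and a continuous map $\Psi:\mathcal D\setminus Z\to\mathbb R^m\setminus\{0\}$ such that:*

(a) *The curves $\{x=x_0\}$, for $x_0\in Z$, are mutually separated Kasner observers.*

(b) *If $|S^+(x_0)|\ge\eta/2$, then $x_0\notin Z$ and $\Psi(x_0)=S^+(x_0)$.*

(c) *If $x_0,x_1\in Z$, then $|S^+(x_0)-S^+(x_1)|\le\frac\eta4|x_0-x_1|$.*

*Proof.* There is a $C_1\ge1$, independent of $\kappa,\delta,\eta$, such that at $\tau=0$
$$\|V\|_r\le C_1\delta,\qquad w<C_1\kappa\eta,\qquad \|\hat V\|_{r-1}\le C_1\kappa\eta|x_0-x_1|.$$
Here $\hat V$ is the difference, as a function of $\xi$, of the solutions centred at $x_0$ and $x_1$. Put $R=4C_1\kappa$. Choose $\varepsilon\le\varepsilon_0$ with
$$C_0\varepsilon(1+R^2)^2\le\sigma,$$
and set $\delta=\varepsilon/(4R)$. Let $\beta(\tau)=\frac\eta2e^{-\sigma\tau}$.

**Only $u$ can escape.** Consider an initial interval of existence on which $|u|\le\beta$. We claim that $w<R\beta$ there. This holds at $\tau=0$. At a first time of equality, (3.4) would give $\frac12(w^2)'\le-2\sigma w^2$, whereas $\frac12(R^2\beta^2)'=-\sigma w^2$. This is impossible.

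By (3.5), the central value of $X$ moves by at most $\eta$, and that of $|Y|$ decreases. Hence
$$\|V\|_r\le2C_1\delta+\eta+(1+R)\eta/2\le\varepsilon/2.$$
By Lemma 3.2, the solution continues for as long as $|u|\le\beta$.

Let $T_*(x_0)\in[0,\infty]$ be the first time at which $|u|\ge\beta$. Define
$$Z=\{T_*=\infty\},\qquad \Psi(x_0)=u(T_*(x_0))\quad\text{for } x_0\notin Z.$$
Property (b) is immediate.

**Continuity.** Let $T_*(x_0)<\infty$. If $|u(0)|>\beta(0)$, then $T_*=0$ near $x_0$. Otherwise $|u|=\beta$ at $T_*$, and there (3.4) gives $\frac12(|u|^2)'\ge3\sigma\beta^2$. So $|u|-\beta$ is negative before $T_*$ and positive just after it.

The solution with a nearby centre satisfies $\|V\|_r<\varepsilon$ up to its own exit time, so (3.7) applies until then. Its exit time and exit value are therefore close to those of $x_0$. Thus $\mathcal D\setminus Z$ is open and $\Psi$ is continuous.

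**Proof of (c).** For $x_0,x_1\in Z$, put $\Theta=R^2|\zeta|^2-\omega^2$. Where $\Theta>0$, (3.6) gives
$$\tfrac12\Theta'\ge\big(4\sigma R^2-C_0\varepsilon(1+R^2)^2\big)|\zeta|^2\ge3\sigma\Theta.$$
Since $\Theta$ is bounded on $[0,\infty)$, we must have $\Theta(0)\le0$. Hence $R|\zeta(0)|\le C_1\kappa\eta|x_0-x_1|$, which is (c).

**Proof of (a).** Let $x_0\in Z$ and $\gamma=\{x=x_0\}$. We have $|u|+w=O(e^{-\sigma\tau})$. By (3.5) and Sobolev embedding, there is a constant $U_\infty=(X_\infty,0)$ such that
$$|U-U_\infty|+|DU|+|Y|=O(e^{-\sigma\tau})\qquad\text{on }\Omega(x_0).$$
Since $Q\ge\lambda$, the number $\theta=\operatorname{tr}K_\infty$ is positive and the eigenvalues of $K_\infty/\theta$ are less than $1$. By (2.4), these eigenvalues and $-\Pi_\infty/\theta$ are the parameters of a Kasner solution.

Along $\gamma$, (2.1) gives $N=N_\infty e^{-\theta\tau}(1+O(e^{-\sigma\tau}))$ with $N_\infty>0$. Moreover,
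$$(\mathcal T+\lambda)D\log N=-D\operatorname{tr}K.$$
Integrating at fixed $x$ gives $D\log N=O(e^{-\sigma\tau})$. Let $t(\tau)=\int_\tau^\infty N|_\gamma$ be the remaining proper time on $\gamma$. Then $N=\theta t\,(1+O(e^{-\sigma\tau}))$ on the whole cone.

The connection coefficients of the frame $(e_0,e_I)$ are the components of $N^{-1}(K,\Gamma,A)$, up to sign. So $N^2R_{\alpha\beta\mu\nu}$ is a universal quadratic form in $U$, plus terms linear in $\mathcal TU$ and $EU$. The latter terms are $O(e^{-\sigma\tau})$ by (2.2).

The limiting Kasner solution, with $N=\theta t$ and a constantly rotated frame, has $U\equiv U_\infty$. Comparing the two expressions gives
$$t^2R_{\alpha\beta\mu\nu}=\mathring R_{\alpha\beta\mu\nu}+O(t^{\sigma/\theta})\qquad\text{on }\Omega(x_0).$$
The Kretschmann scalar thus blows up along $\gamma$, so $\gamma$ is past inextendible. By (3.8), the part of $J^+(\gamma)$ below the initial hypersurface lies in $\{|\xi|\le1/2\}$. Hence $\gamma$ is a Kasner observer.

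Finally, consider two such open cones inside the development. Their intersection contains the causal future of each of its points, up to the initial hypersurface. The two functions $\tau$ solve the same Cauchy problem there, so they agree, and then so do the coordinates $x$. Thus $|x_0-x_1|\le2e^{-\lambda\tau}$ on the intersection, and the observers are separated. ∎

## 4. The choice of the observer

### 4.1. Exponents of index six

**Lemma 4.1.** *For $n\ge6$, the set $\mathcal P_n$ is non-empty. Its elements are admissible of index 6, with*
$$S^+=(C_{IJn})_{1\le I<J\le4}.$$
*For $3\le n\le5$, no vacuum Kasner solution is admissible of index at most $n$.*

*Proof.* By (1.2) and the ordering, $q_n-q_I-q_J$ is positive for $I<J\le4$, and all other rates are negative. The largest rate is $q_n-q_1-q_2<q_1$.

A positive vector $q$ can be rescaled to satisfy the vacuum Kasner relations exactly when
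$$G(q):=\Big(\sum q_j\Big)^2-(n-1)\sum q_j^2=0.$$
Take
$$q=(1,1,1,1,2,\dots,2,3)+s(1,\dots,1).$$
Then $G(q)=ns^2+2(2n-3)s-(n-2)$, which has a zero in $(0,1)$. The homogeneous inequalities (1.2) hold for every $s\in(0,1)$. So $\mathcal P_n\neq\emptyset$.

The last assertion is not used below. The set $\{G\ge0,\ \sum q_j\ge0\}$ is a round convex cone, so a sum of non-proportional elements has $G>0$. Admissible exponents lie in the polyhedral cone
$$0\le q_1\le\dots\le q_n\le2q_1+q_2.$$
It is generated by $(0,1,\dots,1)$ and the vectors $(1,\dots,1,3,\dots,3)$ with at least two ones and possibly no threes. For $n\le4$, all generators have $G\ge0$. Equality holds only for $(0,1,\dots,1)$ and $(1,1,1,3)$, and neither is admissible.

For $n=5$, an index of at most 5 also forces $q_4\le q_2+q_3$ and $q_5\le q_3+q_4$. Writing vectors as strings of digits, the resulting cone is generated by
$$01111,\ 11123,\ 11111,\ 11112,\ 11122,\ 11233,\ 11333,\ 12224,\ 12244,\ 22336.$$
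The first two have $G=0$ and are not admissible. The others have $G>0$. ∎

### 4.2. A flat manifold that forces a zero

Let $n\ge7$. Write elements of $\mathbb Z_2^6$ as $(z_1,\dots,z_6)$, and set $z_j=0$ for $j>6$. Define linear forms on $\mathbb Z_2^6$ by
$$\mu_1=\mu_3=\mu_4=0,\quad \mu_2=z_1,\quad \mu_5=z_2+z_3,\quad \mu_6=z_4+z_5,\quad \mu_n=z_4+z_6,$$
with $\mu_j$ arbitrary for $6<j<n$. Let $\mathbb Z_2^6$ act on $\mathbb T^n$ by
$$x_j\mapsto(-1)^{\mu_j}x_j+\pi z_j. \tag{4.1}$$
If $j$ is the first index with $z_j=1$, then $\mu_j=0$, so $x_j$ is translated by $\pi$. Hence the action is free, and closed unit balls embed in the quotient $\Sigma$.

Every Kasner metric descends to $\Sigma$. If $n\ge8$, we can choose $\mu_7$ so that $\sum\mu_j=0$, and then $\Sigma$ is orientable.

A linear form $\mu$ defines a real line bundle $\mathcal L_\mu$ on $\Sigma$. Its sections are the functions on $\mathbb T^n$ that transform by the sign $(-1)^\mu$. We also write $\mu$ for $w_1(\mathcal L_\mu)\in H^1(\Sigma;\mathbb Z_2)$. Put
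$$\mathcal W=\bigoplus_{1\le I<J\le4}\mathcal L_{\mu_I+\mu_J+\mu_n}.$$

**Lemma 4.2.** *The Stiefel–Whitney class $w_6(\mathcal W)$ is non-zero.*

*Proof.* The pair $(\cos x_j,\sin x_j)$ is a nowhere vanishing section of $\mathcal L_{z_j}\oplus\mathcal L_{z_j+\mu_j}$. Hence $z_j^2=z_j\mu_j$, that is,
$$z_1^2=z_3^2=z_4^2=0,\quad z_2^2=z_1z_2,\quad z_5^2=z_5(z_2+z_3),\quad z_6^2=z_6(z_4+z_5).$$

The first six coordinates define a quotient $\Sigma_6$ of $\Sigma$. It is an iterated circle bundle, known as a real Bott manifold [KM], and $z_j$ is non-trivial on the $j$-th fibre. By the Leray–Hirsch theorem, $z_1\cdots z_6\ne0$ on $\Sigma_6$. The projection $\Sigma\to\Sigma_6$ has the section $x_7=\dots=x_n=0$, so this product is also non-zero on $\Sigma$.

Put $z=z_4+z_6$ and $y=z_4+z_5$. Three of the six pairs contain the index 2, so
$$w_6(\mathcal W)=z^3(z+z_1)^3=z^6+z_1z^5.$$
The relations give, in turn,
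$$z_5^3=z_1z_2z_5,\qquad y^4=z_5^4=z_1z_2z_3z_5,\qquad y^5=z_1z_2z_3z_4z_5.$$
Since $z^2=z_6^2=z_6y$, we get $z^6=z_6y^5=z_1\cdots z_6$. Moreover,
$$z^5=z_6y^3(z_4+y)=z_6\,y\,z_5^3$$
is a multiple of $z_1$, so $z_1z^5=0$. Hence $w_6(\mathcal W)=z_1\cdots z_6\neq0$. ∎

*Proof of Theorem 1.3.* Take $\delta$ from Theorem 3.3 with $\kappa=1$, and let $\eta=\delta$. On the Kasner slice $t=t_0$, with $N=t_0$, we have $V_0=(0,\operatorname{diag}t_0^{q_I})$. Fix $t_0$ so small that $|V_0|<\delta/2$.

By Cauchy stability, all data close enough to the Kasner data at $t=1$ have a development containing a Cauchy hypersurface whose data are as close as we wish to those at $t=t_0$. Lift the latter data to $\mathbb R^n$. Take $N=t_0$, and obtain the frame from $\partial_1,\dots,\partial_n$ by the Gram–Schmidt process. If $\mathcal U$ is small enough, (3.9) holds on $\mathcal O=\mathbb R^n$.

A deck transformation sends $e_I$ to $(-1)^{\mu_I}e_I$. It maps cones to cones and preserves all our norms. By the uniqueness in Lemma 3.2, it also maps the solutions on these cones to each other. It therefore preserves $T_*$ and multiplies $C_{IJn}$ by $(-1)^{\mu_I+\mu_J+\mu_n}$.

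Consequently $Z$ descends to a compact subset of $\Sigma$, and $\Psi$ descends to a nowhere vanishing section of $\mathcal W$ over $\Sigma\setminus Z$. Thus $w_6(\mathcal W)$ vanishes on $\Sigma\setminus Z$. By Lemma 4.2, $Z$ is non-empty.

By Poincaré duality, there is a class $c\in H^{n-6}(\Sigma;\mathbb Z_2)$ with $w_6(\mathcal W)\,c\ne0$. If $\dim Z<n-6$, then $c$ vanishes in the Čech cohomology of $Z$, and hence on an open neighbourhood of $Z$. That neighbourhood and $\Sigma\setminus Z$ cover $\Sigma$, so the product would vanish. Therefore $\dim Z\ge n-6$, and Theorem 3.3(a) completes the proof. ∎

### 4.3. Open sets of data on the torus

Write $x=(x',x'')\in\mathbb R^m\times\mathbb R^{n-m}$.

**Proposition 4.3 (A local criterion).** *Let $m\le n$ and $\mathcal O=\{|x|<3\}$. In addition to the hypotheses of Theorem 3.3, assume that*
$$\sup_{\mathcal O}|S^+-\eta x'|<\eta/4,\qquad \sup_{\mathcal O}\|d(S^+-\eta x')\|<\eta/4. \tag{4.2}$$
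*Then $Z\cap\{|x'|\le1,\ |x''|\le1\}$ is the graph of a 1-Lipschitz function $x'=f(x'')$ on $\{|x''|\le1\}$.*

*Proof.* Fix $x''$. On $|x'|=1$, Theorem 3.3(b) gives $\Psi=S^+$, so $\Psi\cdot x'>0$. By Brouwer's theorem, this boundary map has no continuous nowhere vanishing extension to the disc. Hence the disc meets $Z$.

For two points of $Z$, Theorem 3.3(c) and (4.2) give $|x_0'-x_1'|\le\frac12|x_0-x_1|$. Therefore $|x_0'-x_1'|\le|x_0''-x_1''|$. ∎

**Remark 4.4.** The proof of (c) used only that $\|V\|_r<\varepsilon$ for all time on both cones. So the solution around every other centre in $\{|x'|\le1,\ |x''|\le1\}$ reaches $\|V\|_r=\varepsilon$, however small $\eta$ is. In this sense the Kasner observers form a spike.

It remains to find solutions of the constraints that satisfy the criterion. In vacuum, we order the six pairs and attach a linear form to each:
$$\ell_{12}=x_1,\quad \ell_{23}=x_2,\quad \ell_{34}=x_3,\quad \ell_{41}=x_4,\quad \ell_{13}=x_1+x_5,\quad \ell_{24}=x_2+x_n.$$
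These forms are independent because $n\ge6$. We use the same ordered pairs for the components of $S^+$. In the matter case of Theorem 1.4, the positive rates are the three copies of $a/\sqrt3-1/3\in(0,2/3)$, and all other rates are negative. That solution is therefore admissible of index 3, with $S^+=\mathcal B$. There we put $\ell=(x_2,x_3,x_1)$.

**Lemma 4.5.** *In either case of Theorem 1.4, let $0<t_0\le1$. For small $s$, there are smooth data on $\mathbb T^n$, with $N=t_0$ and a frame, which converge to the Kasner data at $t=t_0$ as $s\to0$. In every $C^j$ norm they satisfy*
$$V_0=(0,\operatorname{diag}t_0^{q_I})+s\dot V+O(s^2),\qquad S^+=s\sin\ell+O(s^2),$$
*where the sine is taken componentwise. Every $C^j$ norm of $\dot V$ is bounded independently of $t_0$.*

*Proof.* Put $f_I=t_0^{q_I}$. In the matter case, keep $h$, $k$ and $\phi$ at their Kasner values, and set
$$\mathcal E=0,\qquad \mathcal B=s\sin\ell,\qquad \Pi=-\big(\tfrac13-|\mathcal B|^2\big)^{1/2}.$$
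The field $\mathcal B$ is divergence free, and the momentum and Gauss constraints are trivial. The Hamiltonian constraint is $\frac23=2\Pi^2+2|\mathcal B|^2$, which holds.

In vacuum, the constraints are scale invariant. We may therefore work with the metric for which the $E_I$ are orthonormal, and with $K$ as second fundamental form.

**An approximate solution.** Let $\psi_J=-\sum_If_I^{-1}\cos\ell_{IJ}$, summed over those listed pairs whose second index is $J$. Thus $\psi_J=0$ for $J\ge5$, and $\psi_J$ never depends on $x_J$. Define
$$E_J=f_J\partial_J+s\psi_Jf_n\partial_n\qquad\text{(no summation)},$$
and let $h_s$ make this frame orthonormal. To first order in $s$, the only non-zero structure coefficients are, up to antisymmetry,
$$C_{IJn}=s\sin\ell_{IJ}\ \text{ for the six pairs},\qquad C_{53n}=s\frac{f_5}{f_1}\sin\ell_{13},\qquad C_{n4n}=s\frac{f_n}{f_2}\sin\ell_{24}.$$
Let $K_s$ have the frame components $\operatorname{diag}p$, except that
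$$K_{24}=K_{42}=s(p_4-p_n)\frac{f_n}{f_2^2}\cos\ell_{24}.$$

Then $\operatorname{tr}K_s=1$ and $|K_s|^2=1+O(s^2)$. The first variation of the scalar curvature is $-2\sum_Jf_nf_J\partial_n\partial_J\psi_J=0$.

The $J$-component of the divergence of the diagonal part of $K_s$ is $\sum_I(p_J-p_I)C_{IJI}$. To first order, it is non-zero only for $J=4$, where it is cancelled by $f_2\partial_2K_{24}$. Also $\partial_4K_{24}=0$. Both constraints therefore hold up to $O(s^2)$.

All first-order coefficients are bounded independently of $t_0$. This follows from the ordering of the $q_I$ and from $q_n>q_3+q_4\ge2q_2$.

**The correction.** We use the conformal method. Let $\hat K_s$ be the trace-free part of $K_s$. For a vector field $\Xi$, let $\mathbb L\Xi$ be the trace-free part of the Lie derivative of $h_s$ along $\Xi$. The data
$$h=\varphi^{\frac4{n-2}}h_s,\qquad K=\tfrac1nh+\varphi^{-2}(\hat K_s+\mathbb L\Xi)$$
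satisfy the constraints if, with respect to $h_s$,
$$\operatorname{div}(\hat K_s+\mathbb L\Xi)=0,$$
$$-\tfrac{4(n-1)}{n-2}\Delta\varphi+\mathrm{Scal}\,\varphi+\tfrac{n-1}n\varphi^{\frac{n+2}{n-2}}-|\hat K_s+\mathbb L\Xi|^2\varphi^{-\frac{3n-2}{n-2}}=0.$$

At $(s,\Xi,\varphi)=(0,0,1)$, the linearization in $(\Xi,\varphi)$ is triangular. Its diagonal entries are $\operatorname{div}\mathbb L$ and $\frac{4(n-1)}{n-2}(1-\Delta)$. The kernel and cokernel of the first are the constant vector fields.

The tensors $h_s$ and $K_s$ are invariant under $x\mapsto-x$. We may thus restrict to even $\varphi$ and to $\Xi$ with odd components. On these spaces the linearization is an isomorphism $H^{j+2}\to H^j$. The implicit function theorem and elliptic regularity give smooth solutions with $(\Xi,\varphi-1)=O(s^2)$ in every Sobolev norm. We use the frame $\varphi^{-2/(n-2)}E_I$. ∎

*Proof of Theorem 1.4.* Near the origin, use the linear coordinates
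$$x'=10\,\ell,\qquad x''=10\,(x_6,\dots,x_{n-1}),$$
where $x''$ is absent if $n=m$. Put $\eta=s/10$, with $s>0$. By Lemma 4.5,
$$S^+=10\eta\sin(x'/10)+O(\eta^2).$$
So (4.2) holds for small $s$.

The background frame has constant components in these coordinates, and the bounds on $\dot V$ are independent of $t_0$. Hence there is a $\kappa$, independent of $t_0$, such that the second inequality in (3.9) holds for all sufficiently small $s$. Fix this $\kappa$ and the corresponding $\delta$. Then fix $t_0$ so small that the background frame has size less than $\delta/2$. All hypotheses of Proposition 4.3 now hold for every sufficiently small $s>0$.

For fixed $s$, conditions (3.9) and (4.2) are strict inequalities on finitely many derivatives. They persist for all nearby data, without any symmetry, if we keep $N$ and adjust the frame by the Gram–Schmidt process. Proposition 4.3 and Theorem 3.3(a) give the required observers in each of the resulting developments.

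Finally, we apply Cauchy stability. As $s\to0$, the solutions from Lemma 4.5 induce data that converge to the Kasner data at $t=1$. Each of these data sets has an open neighbourhood whose developments contain a hypersurface satisfying the criterion. The union of these neighbourhoods is the required open set. ∎
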